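\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\hn}{\mathcal H^{N-1}}
\newcommand{\as}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\exc}{exc}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}}

\begin{document}
\title[Open minimizers for the Robin eigenvalues]{Open minimizers for the $k$-th eigenvalue of the Robin-Laplacian with volume constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

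\begin{abstract}
We prove that, in every dimension $N\ge2$ and for every positive boundary parameter, the $k$-th Robin eigenvalue attains its minimum under a volume constraint on a bounded open set. The topological boundary of this set is rectifiable, its measure obeys an explicit bound, and it is $C^\infty$ around almost every point of the reduced boundary. The same holds for every nondecreasing lower semicontinuous function of finitely many eigenvalues. We also deduce that the optimal $k$-th eigenvalue is multiple for $k\ge2$, including in the plane.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Om\subset\R^N$, $N\ge2$, be a bounded Lipschitz open set and let $\beta>0$. The Robin eigenvalues $0<\lambda_1(\Om)\le\lambda_2(\Om)\le\dots$ are the numbers $\lambda$ for which the problem
$$
-\Delta u=\lambda u\ \text{ in }\Om,\qquad \partial_\nu u+\beta u=0\ \text{ on }\partial\Om
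$$
has a nonzero solution. Equivalently,
$$
\lambda_k(\Om)=\min_{\substack{V\subset H^1(\Om)\\ \dim V=k}}\ \max_{v\in V\setminus\{0\}}\frac{\int_\Om|\nabla v|^2\,dx+\beta\int_{\partial\Om}v^2\,d\hn}{\int_\Om v^2\,dx}.
$$
This paper concerns the problem
\begin{equation}\label{eq:pb}
\inf\{\lambda_k(\Om):\ \Om\text{ bounded, open and Lipschitz},\ |\Om|=m\}.
\end{equation}
The solution is a ball for $k=1$ (Bossel \cite{Bo}, Daners \cite{Da}) and two equal balls for $k=2$ (Kennedy \cite{Ke}). For $k\ge3$, computations indicate that the optimal shape changes with $\beta$ \cite{AFK}, and the first question is whether an optimal domain exists at all. See \cite{BFK} for a survey.

Three earlier works are closest to ours. Bucur and Giacomini \cite{BG} relaxed \eqref{eq:pb} to a free discontinuity problem for $\R^k$-valued functions and found a minimizer with bounded support. This support is only known to be measurable, and the jump set could be dense or have infinite measure. Nahon \cite{Na} obtained open minimizers for coercive functionals $F(\lambda_1,\dots,\lambda_k)$ whose partial derivatives are \emph{all strictly positive}. For $\lambda_k$ itself he left the existence of an open minimizer unresolved, and showed that relaxed minimizers satisfy $\lambda_{k-1}=\lambda_k$ if $N\ge3$. Cito and Giacomini \cite{CG} replaced the volume constraint by a perimeter constraint, and proved existence among sets of finite perimeter with a rectifiable inner crack.

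We prove that the infimum \eqref{eq:pb} is attained on a bounded open set whose topological boundary is rectifiable and has finite measure, for all $N$, $k$, $\beta$ and $m$ (Theorem \ref{th:1}). The boundary is smooth around almost every point of its reduced part. The result extends to every nondecreasing lower semicontinuous $F$, without strict monotonicity or coercivity (Theorem \ref{th:2}). For comparison, the general existence theorems for Dirichlet eigenvalues \cite{Bu,MP,KL} produce quasi-open sets.

\medskip
The difficulty is the following. When all derivatives of $F$ are positive, the vector $u$ of eigenfunctions almost minimizes a single energy of Mumford--Shah type, and the methods of \cite{DCL,BL,CK} apply. For $\lambda_k$, which is multiple at the optimum, a competitor is useful only if it lowers a \emph{matrix} of energies in all directions. A small piece of boundary contributes roughly a multiple of the rank one matrix $u\otimes u$, so deleting it cannot pay for the resulting increase of volume and Dirichlet energy. We use two constructions that do give matrix inequalities.

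The first is a surgery. Replacing $\Om$ by a subset $E$ that minimizes $Per(E)-\kappa|E|$, with $\kappa>\beta+\lambda_k/\beta$, raises none of the first $k$ eigenvalues. This supplies the perimeter bound that is a hypothesis in \cite{CG}, together with uniform trace and Sobolev inequalities. The computation is related to Cheeger's inequality for the Robin problem \cite{Bo}. Surgeries of a different kind are known in the Dirichlet case \cite{MP,BM}.

The second shows that the boundary is closed. If it is not, we find a small and sparse cluster of holes and cracks. We fill it in, and spend a fraction of the saved perimeter on a few round holes. The cost of the filling is homogeneous of degree $N$ in the size of the cluster, while the saving has degree $N-1$. Adding $1/N$ times the first variation under a local dilation therefore cancels the cost, as a matrix, and leaves part of the saving. That first variation is produced by a fixed finite family of vector fields, in the spirit of Almgren's volume-fixing variations \cite[Chapter 29]{Ma}.

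\medskip
Section \ref{sec:prel} recalls the setting of \cite{CG}, and Section \ref{sec:main} states the results. Section \ref{sec:surg} contains the surgery and Section \ref{sec:loc} the local estimates. The proofs are completed in Section \ref{sec:proofs}.

\section{Notation and preliminaries}\label{sec:prel}

\subsection{Basic notation}
We fix $N\ge2$, $\beta>0$, $k\ge1$ and set $q:=2N/(N-1)$. We follow \cite{AFP} for $BV$ and $SBV$ functions. Thus $\nabla v$ is the approximate gradient, $J_v$ the jump set, $\partial^*E$ the reduced boundary and $E^1$ the set of points of density one. Inclusions between rectifiable sets are meant up to $\hn$-null sets. We write $B_r=B_r(0)$. Quadratic forms on $\R^k$ are identified with symmetric matrices. If $v$ is $\R^k$-valued and $e\in\R^k$, we set $v_e:=e\cdot v$.

\subsection{Admissible geometries}
Following \cite{CG}, let $\as$ be the class of pairs $G=(\Om,\Gamma)$, where $\Om$ has finite perimeter, $0<|\Om|<\infty$, and $\Gamma\subset\Om^1$ is countably rectifiable with $\hn(\Gamma)<\infty$. We set
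$$
K:=\partial^*\Om\cup\Gamma,\qquad \mu:=\hn\lfloor\partial^*\Om+2\hn\lfloor\Gamma,\qquad \Sigma:=\operatorname{spt}\mu .
$$
In integrals with respect to $\mu$, a $BV$ function is represented by its inner trace on $\partial^*\Om$ and by each of its two traces on $\Gamma$:
$$
\int g\,d\mu:=\int_{\partial^*\Om}g^+\,d\hn+\int_\Gamma(g^++g^-)\,d\hn .
$$
Let $\Theta(G)$ be the space of $v\in SBV(\R^N)$ that vanish outside $\Om$ and satisfy $J_v\subset K$ and
$$
a_G(v):=\int|\nabla v|^2\,dx+\beta\int v^2\,d\mu<\infty .
$$
Its bounded elements form the subspace $\Theta_b(G)$. By \cite[Section 3]{CG}, $(\Theta(G),a_G)$ is a Hilbert space compactly embedded in $L^2(\Om)$. The eigenvalues $\lambda_i(G)>0$ of $a_G$ are given by the min-max formula, and the eigenfunctions are bounded. Scaling gives
\begin{equation}\label{eq:scal}
\lambda_i(tG)\le\max\{t^{-1},t^{-2}\}\,\lambda_i(G).
\end{equation}
A bounded open set $A$ whose boundary is rectifiable and of finite measure is identified with $(A,\partial A\cap A^1)$. For Lipschitz sets this gives the classical eigenvalues.

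\begin{theorem}[{\cite[Theorems 5.1, 5.3, 5.4 and Remark 5.5]{CG}}]\label{th:CG}\
\begin{itemize}
\item[(a)] Let $G_n\in\as$ satisfy $\mu_n(\R^N)\le C$ and $1_{\Om_n}\to1_\Om\ne0$ in $L^1$. Then there are a subsequence and $G=(\Om,\Gamma)\in\as$ with $\mu(\R^N)\le\liminf\mu_n(\R^N)$ and $\lambda_i(G)\le\liminf\lambda_i(G_n)$ for all $i$. Every $L^2$ limit of functions $v_n\in\Theta(G_n)$ with $a_{G_n}(v_n)\le C$ lies in $\Theta(G)$.
\item[(b)] If $G\in\as$ and $\Om$ is bounded, there are bounded smooth open sets $A_n$ with $\limsup|A_n|\le|\Om|$ and $\limsup\lambda_i(A_n)\le\lambda_i(G)$ for $i\le k$.
\end{itemize}
\end{theorem}

The volume bound in (b) is read off from the construction in \cite{CG}, which approximates $\Om$ in measure and then removes subsets.

\subsection{Regularity for perimeter minimizers}
We use two classical results.

\begin{theorem}\label{th:per}\
\begin{itemize}
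\item[(a)] \emph{(De Giorgi; \cite[Theorem 8.1]{Gi}.)} Put $\mathrm e(r):=|D1_E|(B_r)-|D1_E(B_r)|$. For $\alpha\in(0,1)$ there is $\e(N,\alpha)>0$ such that, if $E$ minimizes the perimeter in $B_r$ and $\mathrm e(r)<\e(N,\alpha)r^{N-1}$, then $\mathrm e(\alpha r)\le\alpha^N\mathrm e(r)$.
\item[(b)] \emph{(Tamanini \cite{Ta}.)} Let $0<\alpha<1/2$ and $x_0\in\partial^*E$. Suppose that $Per(E;B_r(x))\le Per(E';B_r(x))+Cr^{N-1+2\alpha}$ for all small balls near $x_0$ and all $E'$ with $E\Delta E'\Subset B_r(x)$. Then near $x_0$ the set $E$ is equivalent to the subgraph of a $C^{1,\alpha}$ function.
\end{itemize}
\end{theorem}

\section{The main results}\label{sec:main}

\begin{theorem}[\bf Open minimizers of $\lambda_k$]\label{th:1}
For every $m>0$ the minimum
$$
\min\{\lambda_k(G):\ G\in\as,\ |\Om|=m\}
$$
is attained and equals the infimum \eqref{eq:pb}. Every minimizer is a bounded open set $A$ with the properties listed in Theorem \ref{th:3}. If $k\ge2$, then $\lambda_{k-1}(A)=\lambda_k(A)$.
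\end{theorem}

\begin{theorem}[\bf General spectral functionals]\label{th:2}
Let $F:(0,\infty)^k\to\R$ be lower semicontinuous and nondecreasing in each variable. Then $F(\lambda_1,\dots,\lambda_k)$ attains its minimum over $\{G\in\as:|\Om|=m\}$ on a bounded open set with the properties listed in Theorem \ref{th:3}. If $F$ is continuous, the minimum equals the infimum over bounded Lipschitz open sets of volume $m$.
\end{theorem}

Both results rest on a structure theorem in which no functional appears.

\begin{definition}
A geometry $G\in\as$ is \emph{efficient} if no $G'\in\as$ satisfies $|\Om'|\le|\Om|$ and $\lambda_i(G')<\lambda_i(G)$ for all $i\le k$.
\end{definition}

\begin{theorem}[\bf Structure of efficient geometries]\label{th:3}
If $G$ is efficient, there is a bounded open set $A$ with $|A\Delta\Om|=0$ and $\hn(\partial A\,\Delta\,K)=0$. Moreover:
\begin{itemize}
\item[(i)] $\hn(\partial A)\le Per(A)+2\hn(\Gamma)\le(\beta+\lambda_k(A)/\beta)\,|A|$;
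\item[(ii)] $\Theta(G)=H^1(A)$, and $A$ has at most $k$ connected components;
\item[(iii)] near $\hn$-almost every point of $\partial^*A$, the set $A$ is the subgraph of a $C^\infty$ function.
\end{itemize}
\end{theorem}

\begin{remark}
We do not prove that the two-sided part $\Gamma$ of the boundary is empty, or that it is smooth. In particular, we do not claim that the optimal open sets are Lipschitz.
\end{remark}

\section{Surgery and compactness results}\label{sec:surg}

We say that $G$ satisfies $(T_\kappa)$ if
$$
\int g\,d\mu\le|Dg|(K^c)+\kappa\int g\,dx
$$
for every bounded $g\in BV(\R^N)$ with $g\ge0$ and $g=0$ outside $\Om$. Taking $g=1_\Om$ gives $\mu(\R^N)\le\kappa|\Om|$. For $E\subset\Om$ of finite perimeter we put $G_E:=(E,\Gamma\cap E^1)$, with associated $K_E$ and $\mu_E$.

\begin{proposition}[\bf Surgery]\label{pr:surg}
Let $G\in\as$ and $\kappa>\beta+\lambda_k(G)/\beta$. There is $E\subset\Om$ such that $G_E\in\as$ satisfies $(T_\kappa)$ and $\lambda_i(G_E)\le\lambda_i(G)$ for all $i\le k$.
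\end{proposition}

\begin{proof}
For $g\in BV(\R^N)$ with $0\le g\le1_\Om$ set
$$
J(g):=|Dg|(K^c)+\int g\,d\mu-\kappa\int g\,dx .
$$
Inspecting the traces of $1_E$ on $K$ gives $J(1_E)=\mu_E(\R^N)-\kappa|E|$.

\step{Step 1: A minimizing set.}
We check that $E\mapsto Per(E)+2\hn(\Gamma\cap E^1)$ is lower semicontinuous in $L^1$. Changing $\Gamma$ by a set of measure $\e$ changes this functional by at most $2\e$. So we may assume that $\Gamma$ is a finite disjoint union of closed $C^1$ discs. Then $\Gamma=J_g$ for some bounded $g\in SBV(\R^N)$ with $\nabla g\in L^2$. If $E_n\to E$ with bounded perimeters and $|E|>0$, apply Theorem \ref{th:CG}(a) to $(E_n,\Gamma\cap E_n^1)$ and $g1_{E_n}$. The limit crack contains $\Gamma\cap E^1$, and semicontinuity follows.

Hence some $E\subset\Om$ minimizes $J(1_E)$. By the coarea formula $J(g)=\int_0^1J(1_{\{g>t\}})\,dt$, so $J(g)\ge J(1_E)$ for all $g$. Put $I:=\partial^*E\setminus K$ and $R:=\Om\setminus E$.

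\step{Step 2: The trace inequality.}
For $0\le g\le1_E$ we have
$$
0\le J(1_E-g)-J(1_E)=|Dg|\big((K\cup I)^c\big)-\int g\,d\mu_E+\kappa\int g\,dx .
$$
Since $K_E\subset K\cup I$, this is $(T_\kappa)$ for $G_E$.

\step{Step 3: The eigenvalues.}
Let $v\in\Theta(G)$ with $|v|\le1$. The inequality $J(1_E+v^21_R)\ge J(1_E)$ reads
$$
\int v^21_R\,d\mu-\int_Iv^2\,d\hn\ge\int_R\big(\kappa v^2-2|v||\nabla v|\big)\,dx .
$$
Therefore
$$
a_G(v)-a_{G_E}(v1_E)\ge\int_R\big(|\nabla v|^2-2\beta|v||\nabla v|+\beta\kappa v^2\big)\,dx\ge(\beta\kappa-\beta^2)\int_Rv^2\,dx .
$$
By homogeneity this applies to every $v$ in the span of the first $i\le k$ eigenfunctions, and gives
$$
a_{G_E}(v1_E)\le\lambda_i(G)\int_Ev^2\,dx-\big(\beta\kappa-\beta^2-\lambda_i(G)\big)\int_Rv^2\,dx .
$$
The last coefficient is positive. So $v\mapsto v1_E$ is injective on this span, $|E|>0$, and the min-max formula concludes the proof.
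\end{proof}

\begin{lemma}[\bf Sobolev and density estimates]\label{le:sob}
Let $G$ satisfy $(T_\kappa)$. There are $r_0=r_0(N,\kappa)\le1$ and $C,c_0>0$, depending only on $N$, such that the following hold. If $g\in BV$ is bounded and vanishes outside $\Om\cap B_{r_0}(x)$, then
\begin{equation}\label{eq:S1}
\|g\|_{N/(N-1)}+\int|g|\,d\mu\le C|Dg|(K^c).
\end{equation}
If $v\in\Theta_b(G)$ vanishes outside a set $E\subset B_{r_0}(x)$, then
\begin{equation}\label{eq:S2}
\|v\|_2\le C|E|^{1/N}\|\nabla v\|_2,\qquad\|v\|_q^2+\int v^2\,d\mu\le C|E|^{1/N}\|\nabla v\|_2^2 .
\end{equation}
For $r\le r_0$ we have $\mu(B_r(x))\le Cr^{N-1}$. If $x$ lies in the essential closure of $\Om$, in particular if $x\in\Sigma$, then also $|\Om\cap B_r(x)|\ge c_0r^N$.
\end{lemma}

\begin{proof}
For $g\ge0$, the Sobolev inequality and $(T_\kappa)$ give
$$
\|g\|_{N/(N-1)}+\int g\,d\mu\le C|Dg|(K^c)+C\kappa r_0\|g\|_{N/(N-1)} .
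$$
The last term is absorbed if $r_0$ is small, which proves \eqref{eq:S1}. Taking $g=v^2$ and using $\|v\|_2\le|E|^{1/(2N)}\|v\|_q$ gives \eqref{eq:S2}. Taking $g=1_{\Om\cap B_r(x)}$ gives $V^{(N-1)/N}+\mu(B_r(x))\le CV'$ for a.e.\ $r$, where $V(r)=|\Om\cap B_r(x)|$. Both density estimates follow.
\end{proof}

In particular, $\Om$ is covered up to a null set by at most $|\Om|/(c_0r_0^N)$ closed balls of radius $2r_0$.

\begin{proposition}[\bf Compactness]\label{pr:comp}
Let $G_n\in\as$ with $|\Om_n|=m$. There are a subsequence and $G\in\as$ with $|\Om|=m$ and $\lambda_i(G)\le\liminf\lambda_i(G_n)$ for all $i\le k$.
\end{proposition}

\begin{proof}
We may assume that each $\lambda_i(G_n)$ converges in $[0,\infty]$. Indices with infinite limit impose no condition, so after lowering $k$ we may assume that $\lambda_k(G_n)$ is bounded. Apply Proposition \ref{pr:surg} with a fixed $\kappa$. The new geometries satisfy $\mu_n(\R^N)\le\kappa m$ and $c_0r_0^N\le|\Om_n|\le m$. Each is covered by a bounded number of closed balls of radius $2r_0$. Translate the connected components of the union of these balls into a fixed ball, keeping them apart. This does not change the spectrum. Now use compactness in $BV$, Theorem \ref{th:CG}(a), and a dilation.
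\end{proof}

\section{Local estimates and variations for efficient geometries}\label{sec:loc}

From now on $G$ is efficient, $\lambda_i=\lambda_i(G)$, and $u=(u_1,\dots,u_k)$ is an orthonormal family of corresponding eigenfunctions. Constants may depend on $G$. By \eqref{eq:scal}, the set given by Proposition \ref{pr:surg} must have full measure in $\Om$. Hence
\begin{equation}\label{eq:T}
G\text{ satisfies }(T_\kappa)\text{ with }\kappa=\beta+\lambda_k/\beta .
\end{equation}
Thus Lemma \ref{le:sob} applies and $\Om$ is bounded.

We write $G^{x,r}:=(G-x)/r$, with measure $\mu^{x,r}$, and $v^{x,r}(y):=v(x+ry)/r$. If $8r\le r_0$, the scale invariant estimates of Lemma \ref{le:sob} hold for $G^{x,r}$ in $B_8$. For $v\in\Theta_b(G^{x,r})$ we measure the failure of harmonicity by
$$
\gamma(v):=\sup\Big\{\int\nabla v\cdot\nabla\psi:\ \psi\in\Theta_b(G^{x,r}),\ \psi=0\text{ outside }B_6,\ \|\nabla\psi\|_2\le1\Big\}.
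$$
The eigenvalue equations, the boundedness of $u$ and \eqref{eq:S2} give
\begin{equation}\label{eq:gam}
\gamma(u_e^{x,r})\le Cr|e|+C\Big(r^{1-N}\int_{B_{6r}(x)}u_e^2\,d\mu\Big)^{1/2}\le C|e| .
\end{equation}

\subsection{Balls of small excess}
Define
$$
\exc(x,r):=r^{1-N}\big(\mu(B_r(x))-|D1_\Om(B_r(x))|\big),\qquad d(x,r):=r^{-N}\int_{B_r(x)}|\nabla u|^2 .
$$
The quantity $r^{N-1}\exc(x,r)$ is nonnegative and is monotone under inclusion of balls.

\begin{lemma}\label{le:exc}\
\begin{itemize}
\item[(a)] Let $8r_n\le r_0$, $\exc(x_n,8r_n)\to0$ and $G_n:=G^{x_n,r_n}$. Along a subsequence, $\Om_n\to H$ in $L^1(B_8)$ and $\mu_n\rightharpoonup\hn\lfloor\partial H$ in $B_8$. Here $H$ is an open half-space, which may contain or miss $B_8$. If $x_n\in\Sigma$, then $0\in\overline H$.
\item[(b)] There are $\e_0,C>0$ with this property. If $8r\le r_0$ and $\exc(x,8r)\le\e_0$, then for each $v\in\Theta_b(G^{x,r})$ there is $c\in\R$ such that, in the rescaled geometry,
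\begin{equation}\label{eq:P}
\int_{\Om\cap B_7}|v-c|\le C\int_{B_8}|\nabla v|,\qquad\|v-c\|^2_{L^q(\Om\cap B_6)}+\int_{B_6}|v-c|^2d\mu\le C\int_{B_8}|\nabla v|^2 .
\end{equation}
\item[(c)] In (a), let $x_n\in\Sigma$, and let $v_n\in\Theta_b(G_n)$ satisfy $\int_{B_8}|\nabla v_n|^2\le C$ and $\gamma(v_n)\to0$. Along a subsequence, $\nabla v_n\to1_H\nabla w$ in $L^2(B_5)$, where $w$ is harmonic in $B_6$ and even with respect to $\partial H$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $\mu_n(B_8)\le C$. For suitable unit vectors $\nu_n\to\nu$, the nonnegative measures $\mu_n-\nu_n\cdot D1_{\Om_n}$ tend to zero in $B_8$. If $E$ is the limit of $\Om_n$, it follows that
$$
|D1_E|\le\lim\mu_n=\nu\cdot D1_E\le|D1_E| .
$$
So $E$ has constant normal in $B_8$, and coincides there with a half-space. The last assertion follows from the lower volume bound.

(b) We first show that, for suitable $\e_0$ and $C$, every $E\subset\Om$ of finite perimeter with $|E\cap B_8|\le\frac12|\Om\cap B_8|$ satisfies
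$$
|E\cap B_7|^{(N-1)/N}\le Cp,\qquad p:=|D1_E|(B_8\setminus K).
$$
Otherwise we find a sequence as in (a) and sets $E_n$ with $p_n<\frac1n|E_n\cap B_7|^{(N-1)/N}$. By \eqref{eq:S1}, $V(t):=|E_n\cap B_t|$ satisfies $V^{(N-1)/N}\le C(p_n+V')$. For large $n$ this gives $V^{(N-1)/N}\le2CV'$ on $(7,8)$, so $V(8)$ is bounded away from zero. A limit $E\subset H$ of the sets $E_n$ then has $0<|E\cap B_8|\le\frac12|H\cap B_8|$ and no perimeter in the connected set $H\cap B_8$. This is impossible.

The coarea formula now gives the first inequality in \eqref{eq:P}, with $c$ a median of $v$ on $\Om\cap B_8$. For the second, take a cutoff $\phi$ between $B_6$ and $B_7$ and apply \eqref{eq:S2} to $g=\phi^{N+1}(v-c)1_\Om$. The term containing $\nabla\phi$ is handled by Young's inequality, since
$$
\|\phi^N(v-c)\|_{L^2(\Om)}\le\|g\|_q^{N/(N+1)}\|v-c\|_{L^1(\Om\cap B_7)}^{1/(N+1)} .
$$

(c) Subtract from $v_n$, on $\Om_n$, the constant given by (b). Then $v_n$ is bounded in $BV(B_6)\cap L^q(B_6)$, so a subsequence converges in $L^2(B_6)$ to some $w1_H$. By (a) and \eqref{eq:P}, the jump part of $Dv_n$ tends to zero locally in $H\cap B_6$. Hence $w\in H^1(H\cap B_6)$ and $\nabla v_n\rightharpoonup1_H\nabla w$.

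Testing with $\varphi1_{\Om_n}$, $\varphi\in C_c^\infty(B_6)$, shows that $w$ is harmonic with Neumann condition on $\partial H$. Since $0\in\overline H$, it extends to $B_6$ by reflection. Testing with $\varphi v_n$ gives $\int\varphi|\nabla v_n|^2\to-\int_Hw\nabla w\cdot\nabla\varphi=\int_H\varphi|\nabla w|^2$, so the convergence is strong.
\end{proof}

\begin{lemma}[\bf Energy decay]\label{le:dec}
There are $\tau<18^{-N}$ and $\e_1,C>0$ such that, if $x\in\Sigma$, $r\le r_0$ and $\exc(x,r)\le\e_1$, then
$$
d(x,\tau r)\le\max\{\tau^{-1/4}d(x,r),\,C\}.
$$
\end{lemma}

\begin{proof}
Fix $\tau$. If no $\e_1$ and $C$ work, there are balls with $\exc(x_n,r_n)\to0$, $d_n:=d(x_n,r_n)\to\infty$ and $d(x_n,\tau r_n)>\tau^{-1/4}d_n$. By \eqref{eq:gam}, Lemma \ref{le:exc}(c) applies to the components of $d_n^{-1/2}u^{x_n,r_n/8}$. Interior estimates for harmonic functions give $\limsup d(x_n,\tau r_n)/d_n\le C_N$ along the subsequence. This is a contradiction if $\tau^{-1/4}>C_N$.
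\end{proof}

We fix this $\tau$ and take $\e_1\le\e_0$. Two more smallness conditions on $\e_1$, depending only on $N$ and $\tau$, appear in Section \ref{sec:reg}. Let $c_{x,r}\in\R^k$ be the mean of $u$ on $\Om\cap B_r(x)$.

\begin{corollary}\label{co:dec}
Let $x_0\in\Sigma$ with $\exc(x_0,r)\to0$ as $r\to0$. There are $C,\rho_0>0$ and $\bar u\in\R^k$ with this property. If $8r\le\rho\le\rho_0$ and
\begin{equation}\label{eq:good}
x\in\Sigma\cap B_\rho(x_0),\qquad\exc(x,t)\le\e_1\quad\text{for all }t\in[8r,\rho],
\end{equation}
then $|c_{x,r}-\bar u|\le C\rho^{7/8}$ and
\begin{equation}\label{eq:mor}
\int_{B_{8r}(x)}|\nabla u|^2+\frac1{r^2}\int_{\Om\cap B_{6r}(x)}|u-c_{x,r}|^2+\frac1r\int_{B_{6r}(x)}|u-c_{x,r}|^2d\mu\le Cr^{N-1/4}.
\end{equation}
Moreover, $\gamma(u_e^{x,r})\le C(|c_{x,r}\cdot e|+r^{7/8}|e|)$.
\end{corollary}

\begin{proof}
Iterating Lemma \ref{le:dec} at $x_0$ gives $d(x_0,t)\le Ct^{-1/4}$, hence $d(x,\rho)\le C\rho^{-1/4}$. Iterating at $x$ gives $d(x,t)\le Ct^{-1/4}$ for $t\in[8r,\rho]$. Now \eqref{eq:mor} follows from \eqref{eq:P} and the density estimates. Means on nested balls of radii comparable to $t$ thus differ by at most $Ct^{7/8}$. Summing over dyadic scales gives the existence of $\bar u:=\lim_{t\to0}c_{x_0,t}$ and the bound on $c_{x,r}-\bar u$. The last claim follows from \eqref{eq:gam}.
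\end{proof}

\subsection{Harmonic approximation when the boundary is sparse}\label{sec:harm}
In this subsection $x_n\in\Sigma$, $r_n\to0$, and the geometries $G_n=G^{x_n,r_n}$ satisfy $\sigma_n:=\mu_n(B_8)\to0$. By Lemma \ref{le:exc}(a), $|B_8\setminus\Om_n|\to0$. We take $n$ large and omit it, so $\Om$ and $\mu$ refer to $G_n$. For a small fixed $\e_2>0$ put
$$
\delta:=\sigma^{N/(N-1)},\qquad\omega:=\{y\in B_7:\ \mu(B_t(y))>\e_2t^{N-1}\text{ for some }t\le1\}.
$$
The set $\omega$ is open, and the radii in its definition are less than $t_*:=(\sigma/\e_2)^{1/(N-1)}\to0$. Vitali's covering lemma gives, for $U\subset B_7$,
\begin{equation}\label{eq:vit}
|\omega\cap U|\le C\mu(U+B_{t_*})\,\sup_{y\in U}\mu(B_{t_*}(y))^{1/(N-1)}\le C\delta .
\end{equation}
The next lemma is a variant of the approximation results for functions with a small jump set, such as \cite{CCS}. Here the exceptional set does not depend on the function.

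\begin{lemma}[\bf Extension]\label{le:ext}
Up to a null set, $B_6\setminus\Om\subset\omega$. If $\psi\in\Theta_b(G_n)$ vanishes outside $B_5$, there is a bounded $\tilde\psi\in H^1_0(B_6)$ with $\tilde\psi=\psi$ outside $\omega$ and $\|\nabla\tilde\psi\|_2\le C\|\nabla\psi\|_2$. It vanishes at distance greater than $C\delta^{1/N}$ from the support of $\psi$.
\end{lemma}

\begin{proof}
Let $\varrho(y):=\operatorname{dist}(y,\omega^c)\le C\delta^{1/N}$. Consider pairs $y\in B_6$, $t>0$ with $\varrho(y)\le t\le1/9$. For these, $\mu(B_{8t}(y))\le\e_2(9t)^{N-1}$. So, if $\e_2$ is small, \eqref{eq:P} holds at centre $y$ and scale $t$, and the relative isoperimetric inequality keeps $|\Om\cap B_t(y)|/|B_t|$ outside $[1/4,3/4]$. This ratio is continuous in $t$ and close to one at $t=1/9$. Hence it always exceeds $3/4$, which proves the first claim.

Let $\psi_t(y)$ be the average of $\psi$ over $\Om$ with weight $(1-|\cdot-y|/t)_+$. Let $M$ be the maximal function of $|\nabla\psi|$. For two pairs as above with $h:=|y-y'|+|t-t'|\le t/2$, the normalized weights differ by at most $Cht^{-N-1}$. The first inequality in \eqref{eq:P} then gives
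$$
|\psi_t(y)-\psi_{t'}(y')|\le ChM(y).
$$
Set $\tilde\psi(y):=\psi_{\varrho(y)}(y)$ on $\omega\cap B_6$ and $\tilde\psi:=\psi$ elsewhere. For nearby $y,y'$, compare $\tilde\psi(y)$ and $\tilde\psi(y')$ with $\psi_t(y)$ and $\psi_t(y')$, where $t=\varrho(y)+2|y-y'|$. Outside a null set we obtain
$$
|\tilde\psi(y)-\tilde\psi(y')|\le C|y-y'|\,(M(y)+M(y')).
$$
By the maximal theorem, the difference quotients of $\tilde\psi$ are bounded in $L^2$ by $C\|\nabla\psi\|_2$.
\end{proof}

Let $U\Subset U'\subset B_5$ be fixed open sets, let $\psi$ vanish outside $U$, and let $Z$ be smooth and divergence free in $U'$. Then $\int Z\cdot\nabla\tilde\psi=0$, and $\nabla\tilde\psi=\nabla\psi$ a.e.\ outside $\omega$. Therefore
\begin{equation}\label{eq:flux}
\Big|\int Z\cdot\nabla\psi\Big|\le C\|Z\|_{L^2(\omega\cap U')}\|\nabla\psi\|_2 .
\end{equation}

\begin{lemma}[\bf Harmonic approximation]\label{le:harm}
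Assume $|\omega\setminus B_t|=o(\delta)$ for every $t>0$. Let $v\in\Theta_b(G_n)$ satisfy $\int_{B_8}|\nabla v|^2\le1$ and $\gamma:=\gamma(v)=o(\delta^{1/2})$. Then there is $w$, harmonic in $B_4$ with $|\nabla w|+|D^2w|\le C$, such that $z:=(v-w)1_\Om$ satisfies
$$
\int_{B_4}z^2=o(\delta),\qquad\int_{B_3}|\nabla z|^2\le C|\omega|+o(\delta),\qquad\int_{B_3\setminus B_t}|\nabla z|^2=o(\delta)\quad\text{for every }t>0 .
$$
\end{lemma}

\begin{proof}
First let $w$ be any harmonic function in a ball $B_R\subset B_5$ with $\|\nabla w\|_{L^2(B_R)}\le C$, and put $z=(v-w)1_\Om$. Let $\phi$ be a fixed cutoff supported in $U'\Subset B_R$. We have
$$
\int|\nabla(\phi z)|^2=\int(\nabla v-\nabla w)\cdot\nabla(\phi^2z)+\int z^2|\nabla\phi|^2 .
$$
The definition of $\gamma$ and \eqref{eq:flux} with $Z=\nabla w$ yield
\begin{equation}\label{eq:cac}
\|\nabla(\phi z)\|_2\le C_{\phi,U'}\big(\|z\|_{L^2(B_R)}+\gamma+|\omega\cap U'|^{1/2}\big).
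\end{equation}

Fix radii $5=R_0>\dots>R_{N+1}>4$. We construct harmonic functions $w_j$ on $B_{R_j}$ with $\|\nabla w_j\|_2\le C$ and
$$
\|v-w_j\|_{L^2(\Om\cap B_{R_j})}\le C(\delta^{j/(2N)}+\gamma).
$$
By \eqref{eq:P}, we can take $w_0$ constant. Given $w_j$ with $j\le N$, put $B:=B_{R_{j+1}}$ and $\psi:=\phi(v-w_j)1_\Om$, where $\phi$ is a cutoff between $B$ and $B_{R_j}$. By \eqref{eq:cac}, $\|\nabla\psi\|_2\le C\delta^{j/(2N)}$.

On $B$ write $w_j+\tilde\psi=w_{j+1}+\zeta$, with $w_{j+1}$ harmonic and $\zeta\in H^1_0(B)$. The field
$$
h:=\nabla(w_j+\tilde\psi)-\nabla v=\nabla\tilde\psi-\nabla\psi+1_{\Om^c}\nabla w_j
$$
vanishes in $B\setminus\omega$, and $\|h\|_{L^2(B)}\le C\delta^{j/(2N)}$. Let $\varphi\in H_0^1(B)$ solve $-\Delta\varphi=\zeta$, so that $\|\nabla\varphi\|_q\le C\|\zeta\|_2$. Then
$$
\|\zeta\|_2^2=\int_B(h+\nabla v)\cdot\nabla\varphi\le C\big(|\omega|^{1/(2N)}\|h\|_2+\gamma\big)\|\zeta\|_2 .
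$$
Also $\|\psi-\tilde\psi\|_{L^2(\Om)}\le C|\omega|^{1/N}\|\nabla\psi\|_2$ by \eqref{eq:S2}. Since $v-w_{j+1}=\psi-\tilde\psi+\zeta$ on $\Om\cap B$, the induction step is complete. Take $w=w_{N+1}$ and apply \eqref{eq:cac} once more.
\end{proof}

\subsection{A necessary condition for efficiency}
A \emph{competitor} is a pair $(G',u')$ with $G'\in\as$ and $u'\in\Theta(G')^k$. We associate with it two quadratic forms and a number:
$$
\E(G',u'):=\Big(e\mapsto a_{G'}(u'_e),\ \ e\mapsto\int(u'_e)^2,\ \ |\Om'|\Big).
$$
For $X\in C_c^\infty(\R^N;\R^N)$, let $\ell(X)=(P,Q,V)$ be the derivative of $\E$ at $t=0$ when $(G,u)$ is transported by $\mathrm{id}+tX$. With $\dv_K$ the tangential divergence,
\begin{gather*}
P(e)=\int\big(|\nabla u_e|^2\dv X-2\nabla u_e\cdot DX\nabla u_e\big)\,dx+\beta\int u_e^2\dv_KX\,d\mu,\\
Q(e)=\int u_e^2\dv X\,dx,\qquad V=\int_\Om\dv X\,dx .
\end{gather*}
The range $L$ of $\ell$ is a finite dimensional vector space. Put $\eta:=\lambda_1/(4N|\Om|)$. We call a triple $(P,Q,V)$ a \emph{gain of size $s>0$} if
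$$
V\le-s\qquad\text{and}\qquad P(e)+\lambda_k|Q(e)|\le\eta s|e|^2\quad\text{for all }e\in\R^k .
$$

\begin{lemma}\label{le:gain}
Let the competitors $(G_n,u^n)$ coincide with $(G,u)$ outside sets $U_n$. Let $\theta_n\to0$ bound $|U_n|$ and the contributions of $U_n$ to $\E(G,u)$ and to $\E(G_n,u^n)$. Let $\ell_n\in L$ and $s_n>0$ satisfy $\ell_n\to0$ and
$$
|\ell_n|\,(|\ell_n|+\theta_n)=o(s_n).
$$
Then, for large $n$, $\E(G_n,u^n)-\E(G,u)+\ell_n$ is not a gain of size $s_n$.
\end{lemma}

\begin{proof}
Fix finitely many fields whose images under $\ell$ form a basis of $L$. In their span choose $X_n$ with $\ell(X_n)=\ell_n$, so that $\|X_n\|_{C^1}\le C|\ell_n|$. Let $(G',u')$ be the image of $(G_n,u^n)$ under $\mathrm{id}+X_n$. The first variations of $(G_n,u^n)$ and $(G,u)$ along $X_n$ differ by $O(\theta_n|\ell_n|)$. By the area formula,
$$
(P,Q,V):=\E(G',u')-\E(G,u)=\E(G_n,u^n)-\E(G,u)+\ell_n+O(\theta_n|\ell_n|+|\ell_n|^2).
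$$
If the assertion fails, then for some large $n$ we have $V<0$, $|Q(e)|\le|e|^2/2$ and $P(e)+\lambda_k|Q(e)|<2\eta|V||e|^2$ for all $e\ne0$. If only the first $i$ coordinates of $e\neq0$ can be nonzero, this gives
$$
a_{G'}(u'_e)-\lambda_i\int(u'_e)^2\le P(e)+\lambda_k|Q(e)|<4\eta|V|\int(u_e')^2 .
$$
Hence $\lambda_i(G')<\lambda_i\big(1+|V|/(N|\Om|)\big)\le t\lambda_i$ for all $i\le k$, where $t=(|\Om|/|\Om'|)^{1/N}$. By \eqref{eq:scal}, the geometry $tG'$ contradicts efficiency.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{The boundary is essentially closed}

\begin{proposition}\label{pr:closed}
For every $x_0\in\Sigma$ we have $\limsup_{r\to0}r^{1-N}\mu(B_r(x_0))>0$.
\end{proposition}

\begin{proof}
Suppose that $\mu(B_r(x_0))=o(r^{N-1})$. Then Corollary \ref{co:dec} applies at $x_0$.

\step{Step 1: Choice of the balls.}
Choose $\rho_n\le\exp(-n)$ with $\mu(B_{2\rho_n}(x_0))<n^{-N}\rho_n^{N-1}$. Choose $x_n\in B_{\rho_n/2}(x_0)$ at which $K$ has $(N-1)$-density one. Let $t_n$ be the largest $t\le\rho_n$ with $\mu(B_t(x_n))\ge t^{N-1}/n$. Equality holds at $t_n$, and $t_n\le\rho_n/n$. Along a subsequence, $n\mu^{x_n,t_n}$ converges weakly to a Radon measure on $\R^N$. There are two cases.

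\emph{Case (a): the limit has no atom.} We set $r_n:=t_n$.

\emph{Case (b): the limit has an atom.} We zoom in on it slowly. A diagonal argument gives $h_n\to0$ with $nh_n^{N-1}\to\infty$, and new centres $x_n\in\Sigma$ at distance $O(t_n)$ from the old ones, with this property: for $r_n:=h_nt_n$, the measures $nh_n^{N-1}\mu^{x_n,r_n}$ converge to a positive multiple of the Dirac mass at $0$.

In both cases $\sup_{r_n\le t\le\rho_n}t^{1-N}\mu(B_t(x_n))\to0$, so \eqref{eq:good} holds. From now on we use the rescaled notation of Section \ref{sec:harm} and omit $n$. We have $1/(Cn)\le\sigma\le C\mu(B_1)$ and $r\le\exp(-n)$. Hence
\begin{equation}\label{eq:pow}
r^\alpha=o(\delta)\qquad\text{for every }\alpha>0 .
\end{equation}
In case (a), \eqref{eq:vit} gives $|\omega|=o(\delta)$. In case (b), $\mu(B_8\setminus B_t)=o(\sigma)$ for every $t>0$. In both cases $|\omega\setminus B_t|=o(\delta)$.

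\step{Step 2: Normalization.}
Let $c:=c_{x,r}$, so that $c\to\bar u$. Write $u(x+ry)=c+rv(y)$ on $\Om$, with $v=0$ outside $\Om$. Define
$$
\NN(e):=\int_{B_8}|\nabla v_e|^2+|e|^2+r^{-3/4}(c\cdot e)^2,\qquad S(e):=\frac\beta r\,\mu(B_1)\,(c\cdot e)^2 .
$$
We denote by $\RR$ any quantity bounded in modulus by $o(1)(\delta\NN(e)+S(e))$, uniformly in $e$. Corollary \ref{co:dec}, at the scales $r$ and $2r$, gives
\begin{equation}\label{eq:crude}
\NN(e)\le Cr^{-3/4}|e|^2,\quad\gamma(v_e)^2\le Cr^{3/4}\NN(e),\quad\int_{B_{12}}v_e^2\,dy+\int_{B_{12}}v_e^2\,d\mu\le Cr^{-1/4}|e|^2 .
\end{equation}
Apply Lemma \ref{le:harm} to $v_e$ for $e$ in an $\NN$-orthonormal basis, and extend linearly. We obtain $\R^k$-valued $w$ and $z$ such that the estimates of that lemma hold for $w_e$ and $z_e$, uniformly for $\NN(e)\le1$. Since $v$ has mean zero on $\Om\cap B_1$, also $w_e^2\le C\NN(e)$ in $B_4$.

We will replace $(G_n,v)$ by pairs $(G',v')$ that differ from it only in $B_{10}$ and satisfy
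\begin{equation}\label{eq:adm}
\mu'(B_{12})\le C\sigma,\qquad\int_{B_{12}}(v_e')^2\,dy+\int_{B_{12}}(v'_e)^2\,d\mu'\le Cr^{-1/2}\NN(e).
\end{equation}
Such a pair defines a competitor in the original variables, with function $c+rv'$. After division by $r^N$, the ball $B_{12}$ contributes the Dirichlet energy $\int_{B_{12}}|\nabla v_e'|^2$, the volume $|\Om'\cap B_{12}|$, and the boundary and mass terms
\begin{equation}\label{eq:exp}
\begin{aligned}
\frac\beta r\int_{B_{12}}(c\cdot e+rv_e')^2d\mu'&=\frac\beta r\,\mu'(B_{12})(c\cdot e)^2+O(r^{1/8})\NN(e),\\
\int_{\Om'\cap B_{12}}(c\cdot e+rv'_e)^2dy&=O(r^{3/4})\NN(e).
\end{aligned}
\end{equation}
Both errors are of type $\RR$, by \eqref{eq:pow}. The same expansions hold for $(G_n,v)$, also with a bounded weight in the integrals.

\step{Step 3: Filling.}
Choose $t\in(1,2)$ with $\mu(\partial B_t)=0$ and $\hn(\partial B_t\setminus\Om^1)\le C\delta=o(\sigma)$. Let $\phi$ be a cutoff between $B_2$ and $B_3$. Put
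$$
G':=(\Om\cup B_t,\ \Gamma\setminus B_t),\qquad v':=v-\phi z\ \text{ on }\Om,\qquad v':=w\ \text{ on }B_t .
$$
This pair is admissible because $v'=w$ on $\Om'\cap B_2$. Define
$$
W:=|B_1\setminus\Om|,\qquad T(e):=\int|\nabla(\phi z_e)|^2+\int_{B_1\setminus\Om}|\nabla w_e|^2 .
$$
By \eqref{eq:crude},
\begin{equation}\label{eq:orth}
\int\nabla v_e\cdot\nabla(\phi z_e)=\RR .
\end{equation}
Hence the filling changes the Dirichlet energy by $T(e)+\RR$ and the volume by $W+o(\delta)$. Moreover, $\mu'(B_{12})\le\mu(B_{12})-\mu(B_1)+o(\sigma)$.

\step{Step 4: Digging.}
Define $\varsigma$ by $(k^2+2)\hn(\partial B_{2\varsigma})=\mu(B_1)/(2N)$, so that $\varsigma^N$ is comparable to $\delta$. The mean over $y\in B_9$ of the forms $e\mapsto\int_{B_\varsigma(y)}|\nabla v'_e|^2$ is at least $(\varsigma/9)^N\int_{B_8}|\nabla v_e'|^2$. By Carath\'eodory's theorem, this mean is a convex combination of the values at $k^2+1$ points of $\overline B_9$.

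Remove from $G'$ one ball centred at each of these points and one centred at $0$, and restrict $v'$ to what remains. We choose the radii in $(\varsigma,2\varsigma)$, by Fubini's theorem applied to an $\NN$-orthonormal basis, so that the integral of $(v_e')^2$ on each sphere is at most $C\varsigma^{-1}r^{-1/4}\NN(e)$. Then \eqref{eq:adm} still holds.

The holes add at most $\mu(B_1)/(2N)$ to the boundary measure. For some fixed $c_1>0$, they remove at least $c_1\delta$ of volume and at least $c_1\delta\int_{B_8}|\nabla v'_e|^2$ of Dirichlet energy. Let $(P,Q,V)$ be the total change of $\E$ caused by Steps 3 and 4. Since $T\ge0$, we get
\begin{equation}\label{eq:tot}
\begin{gathered}
r^{-N}P(e)\le T(e)-\Big(1-\frac1{2N}\Big)S(e)-c_1\delta\int_{B_8}|\nabla v_e|^2+\RR,\\
r^{-N}Q(e)=\RR,\qquad r^{-N}V\le W-c_1\delta+o(\delta).
\end{gathered}
\end{equation}
We have $\delta r^{-3/4}(c\cdot e)^2\le CS(e)$. Thus, for large $n$,
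\begin{equation}\label{eq:abs}
-\frac1{2N}S(e)-c_1\delta\int_{B_8}|\nabla v_e|^2+\RR\le o(\delta)|e|^2 .
\end{equation}
Set $p:=r^{N-1}\sigma$ and $s:=\frac{c_1}2r^N\delta=\frac{c_1}2p^{N/(N-1)}$. By \eqref{eq:pow}, \eqref{eq:crude} and \eqref{eq:exp}, we can take $\theta=Cp$ in Lemma \ref{le:gain}.

In case (a) we have $T=\RR$ and $W=o(\delta)$. Then $(P,Q,V)$ is a gain of size $s$, which contradicts Lemma \ref{le:gain} with $\ell=0$. Only case (b) remains.

\step{Step 5: A local dilation.}
Fix $X\in C_c^\infty(B_2;\R^N)$ with $X(y)=y$ in $B_1$. Let $\ell^*=(P^*,Q^*,V^*)\in L$ be the first variation along $rX((\cdot-x)/r)$. We claim that
\begin{equation}\label{eq:dil}
r^{-N}P^*=(N-1)S-NT+\RR,\qquad r^{-N}Q^*=\RR,\qquad r^{-N}V^*=-NW+o(\delta).
\end{equation}
This is an asymptotic form of the relation between the $M$-integral and the energy released by a cavity \cite{BR}. The formula for $V^*$ follows from $\int_\Om\dv X=-\int_{\Om^c}\dv X$. The formula for $Q^*$ and the boundary term $(N-1)S+\RR$ follow from \eqref{eq:exp} and $\mu(B_2\setminus B_1)=o(\sigma)$.

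For the Dirichlet term we omit the index $e$ and set
$$
b(\xi,\xi'):=\xi\cdot\xi'\dv X-\xi\cdot DX\xi'-\xi'\cdot DX\xi,\qquad Z:=\nabla w\dv X-DX\nabla w+D^2w\,X .
$$
The field $Z$ has compact support, and it is divergence free because $w$ is harmonic. Moreover, $b(\nabla w,\xi)=\xi\cdot(Z-\nabla(X\cdot\nabla w))$. In particular $\int b(\nabla w,\nabla w)=0$. In $B_2$ put $f:=\nabla v-\nabla w=\nabla(\phi z)-1_{\Om^c}\nabla w$. By \eqref{eq:pow} and \eqref{eq:crude},
$$
\int f\cdot\nabla(X\cdot\nabla w)=\int\nabla v\cdot\nabla(X\cdot\nabla w)=\RR .
$$
Since $b(f,f)=(N-2)|f|^2$ in $B_1$, Lemma \ref{le:harm} gives
$$
\int b(\nabla v,\nabla v)=2\int f\cdot Z+(N-2)T+\RR .
$$
The field $Z_0:=Z-(N-1)\nabla w$ is divergence free in $B_4$ and equals $D^2w(y)y$ in $B_1$. Thus $|Z_0(y)|^2\le C|y|^2\NN$, and $\|Z_0\|^2_{L^2(\omega\cap B_4)}=o(\delta)\NN$. Using \eqref{eq:flux} for $Z_0$, we find
$$
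\int f\cdot Z=(N-1)\Big(\int\nabla(\phi z)\cdot\nabla w-\int_{B_1\setminus\Om}|\nabla w|^2\Big)+\RR=-(N-1)T+\RR .
$$
The last equality uses $\nabla w=\nabla v-\nabla z$ on $\Om$, \eqref{eq:orth} and Lemma \ref{le:harm}. This proves \eqref{eq:dil}.

\step{Step 6: Conclusion.}
In $(P,Q,V)+\ell^*/N$ the terms $T$ and $W$ cancel, and the coefficient of $S$ is $-1/(2N)$. By \eqref{eq:tot} and \eqref{eq:abs}, this triple is a gain of size $s$. By \eqref{eq:pow}, \eqref{eq:crude} and \eqref{eq:dil},
$$
\ell^*/p\to\ell_\infty:=\big((N-1)\beta\,\bar u\otimes\bar u,\ 0,\ 0\big).
$$
Since $L$ is closed, $\ell_\infty\in L$. Put $\ell:=(\ell^*-p\ell_\infty)/N\in L$, so that $|\ell|=o(p)$. The form $\bar u\otimes\bar u$ is nonnegative, so $(P,Q,V)+\ell$ is still a gain of size $s$. Finally $|\ell|(|\ell|+\theta)=o(p^2)=o(s)$, because $N/(N-1)\le2$. This contradicts Lemma \ref{le:gain}.
\end{proof}

\subsection{Smoothness of the reduced boundary}\label{sec:reg}
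We couple energy decay with excess decay, as is done for optimal design problems in \cite{Li,FJ}. The additional point is Step 1, which converts a rank one saving into a gain.

\begin{proposition}\label{pr:reg}
Let $x_0\in\partial^*\Om$ satisfy $\hn(\Gamma\cap B_r(x_0))=o(r^{N-1})$. Then, near $x_0$, the set $\Gamma$ is $\hn$-null and $\Om$ is equivalent to the subgraph of a $C^\infty$ function.
\end{proposition}

\begin{proof}
We have $\exc(x_0,r)\to0$, so Corollary \ref{co:dec} applies. Let $H$ be the tangent half-space at $x_0$, with inner normal $\nu$.

\step{Step 1: A favourable variation.}
We claim that there are $M>0$ and $\ell_0=(P_0,Q_0,-1)\in L$ with
\begin{equation}\label{eq:l0}
P_0(e)+\lambda_k|Q_0(e)|\le M(\bar u\cdot e)^2+\tfrac\eta4|e|^2 .
\end{equation}
Put $m_r(e):=r^N|e|^2+r^{N-1}(\bar u\cdot e)^2$ and $\NN_r(e):=\int_{B_r(x_0)}|\nabla u_e|^2+m_r(e)$. Since $\det\NN_r\ge r^{Nk}$, there are $r_n\to0$ with $\det\NN_{8r_n}\le C\det\NN_{r_n}$. As $\NN_{r_n}\le\NN_{8r_n}$, it follows that $\NN_{8r_n}\le C\NN_{r_n}$.

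Take $0\le\phi\in C_c^\infty(B_1)$ with $\int_{\partial H}\phi=1$, and consider the first variation along $r_n\phi((\cdot-x_0)/r_n)\nu$. Its volume term is $-(1+o(1))r_n^N$. By Corollary \ref{co:dec}, its boundary and mass terms are bounded by $Cr_n^{N-1}(\bar u\cdot e)^2+o(r_n^N)|e|^2$. So it suffices to show that its Dirichlet term $\Pi_n$ satisfies $\Pi_n\le\frac\eta8m_{r_n}$ for large $n$.

If not, choose $e_n$ with $\Pi_n(e_n)>\frac\eta8m_{r_n}(e_n)$ and $\NN_{r_n}(e_n)=r_n^N$. Then $|e_n|\le1$ and $\bar u\cdot e_n\to0$, so Lemma \ref{le:exc}(c) applies to $u_{e_n}^{x_0,r_n}$. Integrating by parts in the limit,
$$
r_n^{-N}\Pi_n(e_n)\to-\int_{\partial H}\phi|\nabla w|^2\,d\hn\le0 .
$$
Hence $r_n^{-N}m_{r_n}(e_n)\to0$, and $\nabla w=0$ on an open piece of $\partial H$. The first fact gives $\int_{H\cap B_1}|\nabla w|^2=1$. The second forces the harmonic function $w$ to be constant. This contradiction proves \eqref{eq:l0}.

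\step{Step 2: Almost minimality.}
There is $C_1$ such that, if $\rho$ is small and \eqref{eq:good} holds, then
\begin{equation}\label{eq:am}
\mu(\overline B_t(x))\le Per(E;\overline B_t(x))+C_1r^{N-1/4}\qquad\text{whenever }t<r\text{ and }E\Delta\Om\subset B_t(x).
\end{equation}
Otherwise there is a sequence, with $\rho\to0$, along which $D:=\mu(\overline B_t(x))-Per(E;\overline B_t(x))$ satisfies $D/r^{N-1/4}\to\infty$. Let $c=c_{x,r}$, and let $\phi$ be a cutoff between $B_r(x)$ and $B_{2r}(x)$. Consider the geometry $(E,\Gamma\setminus\overline B_t(x))$ with the function $(\phi c+(1-\phi)u)1_E$. By Corollary \ref{co:dec}, it changes $\E$ by
$$
(-\beta D\,c\otimes c,0,0)+O(r^{N-1/4})=(-\beta D\,\bar u\otimes\bar u,0,0)+o(D).
$$
By \eqref{eq:l0}, adding $\beta D\ell_0/M$ produces a gain of size $\beta D/(2M)$. Since $D$ and $\theta$ are $O(r^{N-1})$, this contradicts Lemma \ref{le:gain}.

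\step{Step 3: The excess stays small.}
We claim that, if $\rho$ is small and \eqref{eq:good} holds, then $\exc(x,8\tau r)\le\e_1$. Take a sequence of counterexamples with $\rho\to0$, and let $E$ be a limit of the sets $(\Om-x)/r$. By \eqref{eq:am} and the usual gluing along spheres, $E$ minimizes the perimeter in $B_1$, and $\mu^{x,r}\rightharpoonup|D1_E|$ there. In the notation of Theorem \ref{th:per}(a), $\mathrm e(1/2)\le8^{N-1}\e_1$. If $16^{N-1}\e_1<\e(N,18\tau)$, then
$$
\limsup\,(8\tau)^{N-1}\exc(x,8\tau r)\le\mathrm e(9\tau)\le(18\tau)^N8^{N-1}\e_1<(8\tau)^{N-1}\e_1,
$$
a contradiction.

For small $\rho$, all $x\in\Sigma\cap B_\rho(x_0)$ and all $t\in[\tau\rho,\rho]$, we have $\exc(x,t)\le(2/\tau)^{N-1}\exc(x_0,2\rho)\le\e_1$. By the claim and induction, $\exc(x,t)\le\e_1$ for all $t\le\rho$. Now $\exc(x,t)\ge2t^{1-N}\hn(\Gamma\cap B_t(x))$. So, if $\e_1$ is small, $\Gamma$ has no point of density one in $B_\rho(x_0)$, and is $\hn$-null there. Moreover, \eqref{eq:am} holds for all small balls centred on $\Sigma$ near $x_0$. Any ball meeting $\Sigma$ lies in such a ball of twice the radius. By Theorem \ref{th:per}(b), $\Om$ is a $C^{1,\alpha}$ subgraph near $x_0$, with $\alpha=3/8$.

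\step{Step 4: Higher regularity.}
Near $x_0$ the function $u$ is now $C^{1,\alpha}$ up to the boundary, and $u(x_0)=\bar u$. The gains form a convex cone. This cone does not meet $L$, by Lemma \ref{le:gain} with $(G_n,u^n)=(G,u)$ and $\ell_n=\ell/n$. Its interior contains $\ell_0-(M\bar u\otimes\bar u,0,0)$. Hence there is a linear functional
$$
\Lambda(P,Q,V)=\operatorname{tr}(\xi P)+\operatorname{tr}(\xi'Q)+\xi''V
$$
that vanishes on $L$ and is negative at that point. This means $\xi\bar u\cdot\bar u>0$. For $X$ supported near $x_0$, the identity $\Lambda(\ell(X))=0$ reads
$$
\int_{\partial\Om}g\dv_KX\,d\hn+\int_\Om\mathbb T:DX\,dx=0,\qquad g:=\beta\,\xi u\cdot u>0,
$$
where the matrix $\mathbb T$ is a polynomial in $(u,\nabla u)$. Fields supported in $\Om$ show that $\dv\mathbb T=0$, so the second integral equals $-\int_{\partial\Om}\mathbb T\nu_\Om\cdot X\,d\hn$, with $\nu_\Om$ the inner normal. Replacing $X$ by $X/g$ shows that the weak mean curvature of $\partial\Om$ is a smooth function of $(u,\nabla u,\nu_\Om)$. By Schauder theory, $\partial\Om\in C^{j,\alpha}$ implies $u\in C^{j,\alpha}$, and then $\partial\Om\in C^{j+1,\alpha}$. Induction on $j$ ends the proof.
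\end{proof}

\subsection{Proof of Theorem \ref{th:3}}
The measure $\mu$ has zero $(N-1)$-density at $\hn$-almost every point outside $K$ \cite[Section 2.9]{AFP}. By Proposition \ref{pr:closed}, $\hn(\Sigma\,\Delta\,K)=0$. The function $1_\Om$ is a.e.\ constant on each component of $\R^N\setminus\Sigma$. Let $A$ be the union of the components where it equals one. Then $A$ is open and bounded, $|A\Delta\Om|=0$, and $\partial A=\Sigma$ by the lower volume bound. Item (i) follows from \eqref{eq:T}. Item (iii) follows from Proposition \ref{pr:reg}, since $\Gamma$ has zero density at almost every point of $\partial^*\Om$.

Clearly $\Theta(G)\subset H^1(A)$. Conversely, a bounded $v\in H^1(A)$, extended by zero, lies in $\Theta(G)$ by \cite[Proposition 4.4]{AFP}. Applying \eqref{eq:T} to $v^2$ gives $a_G(v)\le C\|v\|^2_{H^1(A)}$. Bounded functions are dense in $H^1(A)$ and $\Theta(G)$ is complete, so $\Theta(G)=H^1(A)$.

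The form $a_G$ therefore splits over the components of $A$, and each of $u_1,\dots,u_k$ can be chosen to live on one component. If there were more than $k$ components, we could discard one and dilate, contradicting efficiency. This proves (ii). \qed

\subsection{Proof of Theorems \ref{th:1} and \ref{th:2}}

\begin{proof}[Proof of Theorem \ref{th:2}]
Apply Proposition \ref{pr:comp} to a minimizing sequence $G_n$. The resulting $G$ satisfies $\min\{\lambda_i(G),\lambda_i(G_n)\}\to\lambda_i(G)$. By monotonicity and lower semicontinuity of $F$, it is a minimizer. The same argument gives a minimizer with the least $\lambda_k$ among all minimizers. By \eqref{eq:scal} this one is efficient, so Theorem \ref{th:3} applies. If $F$ is continuous, take the sets of Theorem \ref{th:CG}(b) and rescale them to volume $m$. By \eqref{eq:scal}, the values of the functional on them tend to the minimum.
\end{proof}

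\begin{proof}[Proof of Theorem \ref{th:1}]
Every minimizer of $\lambda_k$ is efficient. In view of Theorems \ref{th:2} and \ref{th:3}, only the multiplicity remains to be proved. Suppose $\lambda_{k-1}(A)<\lambda_k(A)$.

The function $u_k$ vanishes at some $x\in A$. Otherwise it has constant sign on each component, and $|u_k|$ is a positive eigenfunction for $\lambda_k$. It would have to be orthogonal to $|u_1|$, which is an eigenfunction for $\lambda_1<\lambda_k$, and this is impossible.

Let $A_r:=A\setminus\overline B_r(x)$ and write $e=(e',e_k)$. Since $u$ is smooth near $x$, we have $u_e^2\le C(|e'|^2+r^2e_k^2)$ on $\overline B_r(x)$. For small $r$, therefore,
$$
a_{A_r}(u_e1_{A_r})-\lambda_k\int_{A_r}u_e^2\le-(\lambda_k-\lambda_{k-1})|e'|^2+Cr^{N-1}(|e'|^2+r^2e_k^2)\le Cr^{N+1}|e|^2 .
$$
Thus $\lambda_k(A_r)\le\lambda_k(A)+Cr^{N+1}$, while $|A_r|=m-|B_r|$. By \eqref{eq:scal}, dilating $A_r$ to volume $m$ gives a set with smaller $\lambda_k$ when $r$ is small. This contradicts minimality.
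\end{proof}

\begin{thebibliography}{99}
\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.
\bibitem{AFK} P. R. S. Antunes, P. Freitas, J. B. Kennedy, Asymptotic behaviour and numerical approximation of optimal eigenvalues of the Robin Laplacian, \emph{ESAIM Control Optim. Calc. Var.} 19 (2013).
\bibitem{Bo} M.-H. Bossel, Membranes \'elastiquement li\'ees: extension du th\'eor\`eme de Rayleigh--Faber--Krahn et de l'in\'egalit\'e de Cheeger, \emph{C. R. Acad. Sci. Paris S\'er. I} 302 (1986).
\bibitem{Bu} D. Bucur, Minimization of the $k$-th eigenvalue of the Dirichlet Laplacian, \emph{Arch. Ration. Mech. Anal.} 206 (2012).
\bibitem{BFK} D. Bucur, P. Freitas, J. Kennedy, The Robin problem, in \emph{Shape optimization and spectral theory} (A. Henrot, ed.), De Gruyter, 2017.
\bibitem{BG} D. Bucur, A. Giacomini, Minimization of the $k$-th eigenvalue of the Robin-Laplacian, \emph{J. Funct. Anal.} 277 (2019).
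\bibitem{BL} D. Bucur, S. Luckhaus, Monotonicity formula and regularity for general free discontinuity problems, \emph{Arch. Ration. Mech. Anal.} 211 (2014).
\bibitem{BM} D. Bucur, D. Mazzoleni, A surgery result for the spectrum of the Dirichlet Laplacian, \emph{SIAM J. Math. Anal.} 47 (2015).
\bibitem{BR} B. Budiansky, J. R. Rice, Conservation laws and energy-release rates, \emph{J. Appl. Mech.} 40 (1973).
\bibitem{CK} L. A. Caffarelli, D. Kriventsov, A free boundary problem related to thermal insulation, \emph{Comm. Partial Differential Equations} 41 (2016).
\bibitem{CCS} F. Cagnetti, A. Chambolle, L. Scardia, Korn and Poincar\'e--Korn inequalities for functions with a small jump set, \emph{Math. Ann.} 383 (2022).
\bibitem{CG} S. Cito, A. Giacomini, Minimization of the $k$-th eigenvalue of the Robin-Laplacian with perimeter constraint, \emph{Calc. Var. Partial Differential Equations} (2024). Numbering as in arXiv:2312.16597.
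\bibitem{Da} D. Daners, A Faber--Krahn inequality for Robin problems in any space dimension, \emph{Math. Ann.} 335 (2006).
\bibitem{DCL} E. De Giorgi, M. Carriero, A. Leaci, Existence theorem for a minimum problem with free discontinuity set, \emph{Arch. Ration. Mech. Anal.} 108 (1989).
\bibitem{FJ} N. Fusco, V. Julin, On the regularity of critical and minimal sets of a free interface problem, \emph{Interfaces Free Bound.} 17 (2015).
\bibitem{Gi} E. Giusti, \emph{Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.
\bibitem{Ke} J. Kennedy, An isoperimetric inequality for the second eigenvalue of the Laplacian with Robin boundary conditions, \emph{Proc. Amer. Math. Soc.} 137 (2009).
\bibitem{KL} D. Kriventsov, F. Lin, Regularity for shape optimizers: the degenerate case, \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{Li} F.-H. Lin, Variational problems with free interfaces, \emph{Calc. Var. Partial Differential Equations} 1 (1993).
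\bibitem{Ma} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
\bibitem{MP} D. Mazzoleni, A. Pratelli, Existence of minimizers for spectral problems, \emph{J. Math. Pures Appl.} 100 (2013).
\bibitem{Na} M. Nahon, Existence and regularity of optimal shapes for spectral functionals with Robin boundary conditions, \emph{J. Differential Equations} 335 (2022); arXiv:2102.07591.
\bibitem{Ta} I. Tamanini, Boundaries of Caccioppoli sets with H\"older-continuous normal vector, \emph{J. Reine Angew. Math.} 334 (1982).
\end{thebibliography}
\end{document}
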